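\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Minimal growth rates and subgroups of index two]
{Minimal exponential growth rates of groups and their subgroups of index two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that uniform exponential growth is not inherited by subgroups of finite index. For every $C>1$ we construct a finitely presented group whose minimal exponential growth rate is at least $C$, and which has a subgroup of index two with minimal growth rate $1$. The same groups show that uniform non-amenability can be lost in a subgroup of index two. We also find a group of non-uniform exponential growth whose finite extensions have arbitrarily large minimal growth rates.
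\end{abstract}
\maketitle

\section{Introduction}

For a group $G$ with a finite generating set $S$, denote by $F_{G,S}(n)$ the number of elements which can be written with at most $n$ letters from $S\cup S^{-1}$. This function is submultiplicative, so the \emph{exponential growth rate} of $(G,S)$ satisfies
\begin{equation}\label{eq:omega}
\omega(G,S)=\lim_{n\to\infty}F_{G,S}(n)^{1/n}=\inf_{n\geq1}F_{G,S}(n)^{1/n}.
\end{equation}
The \emph{minimal growth rate} $\Omega(G)$ is the infimum of $\omega(G,S)$ over all finite generating sets. It does not increase under passing to quotients. A group of exponential growth has \emph{uniform} exponential growth if $\Omega(G)>1$, and \emph{non-uniform} exponential growth if $\Omega(G)=1$.

Gromov \cite{Gromov} asked whether the second case occurs, and Wilson \cite{Wilson} showed that it does. Recently Sauer and Schesler \cite{SS} found a finitely presented example, namely Thompson's group $V$, and also an acylindrically hyperbolic example. On the other side, $\Omega(G)$ is attained for hyperbolic groups \cite{FS}. Exact values are known for some free products \cite{Mann}, and for the Baumslag--Solitar groups $BS(1,p)$ and the lamplighter groups $\mathcal L_p=(\Z/p\Z)\wr\Z$ with $p$ prime, by the work of Bucher and Talambutsa \cite{BT}.

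A basic tool in the subject is the inequality of Shalen and Wagreich \cite{SW}: if $H$ has index $k$ in $G$, then
\[
\Omega(G)\geq\Omega(H)^{1/(2k-1)}.
\]
So uniform exponential growth passes from a subgroup of finite index to the whole group. To our knowledge it has not been decided whether it also passes from $G$ to $H$. This is a special case of the question whether uniform exponential growth is a quasi-isometry invariant, which appears in \cite[Question 2]{AN} and is recorded as open in \cite[Appendix A]{Loeh}. It is a particularly restrictive case in which to look for a counterexample, since $G$ and $H$ may differ by a single coset. Our main result shows that even then $\Omega(H)$ puts no upper bound on $\Omega(G)$.

\begin{thm}\label{thm:main}
For every $C>1$ there exists a finitely presented group $G$ with a subgroup $H$ of index two such that
\[
\Omega(G)\geq C\qquad\text{and}\qquad\Omega(H)=1.
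\]
Moreover, there is a constant $M$, independent of $C$, such that for every finite generating set of $G$ some two elements of length at most $M$ freely generate a free group.
\end{thm}

The group $H$ has exponential growth because $G$ has. Hence uniform exponential growth is not an invariant of commensurability, even among finitely presented groups.

The lower bounds in \cite{BT} start from the observation that a homomorphism onto $\Z$ forces every generating set to contain an element acting hyperbolically on a tree. This argument applies equally to subgroups of finite index. We make a homomorphism onto $\Z/2\Z$ play the same role, with a hyperbolic graph in place of the tree, so that the argument is no longer available in the kernel. This step is isolated in the next theorem. Following Hull \cite{Hull}, call a subgroup of a group $Q$ acting on a hyperbolic space \emph{suitable} if it acts non-elementarily and normalizes no nontrivial finite subgroup of $Q$.

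\begin{thm}\label{thm:rips}
Let $Q$ be a finitely generated group, and let $\mathcal A$ be a possibly infinite generating set such that $\mathrm{Cay}(Q,\mathcal A)$ is hyperbolic and $Q$ acts on it acylindrically. Let $K\leq Q$ be a finitely generated suitable subgroup. Then $\Gamma=Q*\langle t\rangle$ has a quotient $\bar\Gamma$ with the following properties, where bars denote images in $\bar\Gamma$.
\begin{enumerate}
\item[(a)] The subgroup $\bar K$ is normal, and there is a natural isomorphism
\[
\bar\Gamma/\bar K\cong (Q/\ncl{K})\times\langle t\mid t^2\rangle .
\]
In particular $\bar Q$ has index two in $\bar\Gamma$.
\item[(b)] The group $\bar\Gamma$ acts acylindrically on a hyperbolic graph, and every element of $\bar\Gamma\setminus\bar Q$ is loxodromic.
\item[(c)] The quotient map is injective on $\mathcal A\cup\{1\}$.
\end{enumerate}
\end{thm}

Part (a) is a variant of the Rips construction \cite{Rips}, in the spirit of \cite{BO,Hull}. The point of the theorem is the control of a whole coset in (b), for which we use the small cancellation theory of Delzant--Gromov \cite{DG} and Coulon \cite{Cou14,Cou16}.

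To apply Theorem \ref{thm:rips} we need finitely presented acylindrically hyperbolic groups with $\Omega=1$. The acylindrically hyperbolic example of \cite{SS} is a common quotient of infinitely many groups. We construct finitely presented ones explicitly, as extensions of right-angled Coxeter groups by $V$. Our generating sets of small growth follow the method of Sauer and Schesler, who place generators of small support at distant vertices of the Schreier graphs of Grigorchuk's group. That method rests in turn on the work of Bartholdi and Erschler on inverted orbits \cite{BE12,BE15}.

For the last statement, let $\partial_SA$ be the set of $a\in A$ such that $as\notin A$ for some $s\in S\cup S^{-1}$. A group is \emph{uniformly non-amenable} \cite{ABLRSV} if $|\partial_SA|/|A|$ has a positive lower bound over all finite generating sets $S$ and all nonempty finite subsets $A$.

\begin{corollary}\label{cor}
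\textup{(a)} There is a finitely generated group of non-uniform exponential growth which is normal of finite index in groups with arbitrarily large minimal growth rates.

\textup{(b)} There is a finitely presented uniformly non-amenable group with a subgroup of index two which is not uniformly non-amenable.
\end{corollary}

\section{Thompson's group acting on a right-angled Coxeter group}\label{sec:groups}

An isometric action is \emph{acylindrical} if for every $r$ there are $R(r)$ and $\nu(r)$ such that, for any two points at distance at least $R(r)$, at most $\nu(r)$ elements move both of them by at most $r$. For such an action on a hyperbolic graph, every element has bounded orbits or is loxodromic \cite[Lemma 2.2]{Bowditch}. A subgroup containing a loxodromic element is virtually cyclic or acts non-elementarily \cite[Theorem 1.1]{Osin}.

Let $\CC=\{0,1\}^{\mathbb N}$. For a finite binary word $u$ put $\iota_u(\xi)=u\xi$. The image $u\CC$ of this map is a \emph{cylinder}. Consider the injective maps $y\colon\CC\to\CC$ for which $\CC$ has a finite partition into cylinders $u\CC$ such that each $y\iota_u$ is of the form $\iota_{u'}$. The surjective ones form Thompson's group $V$, which is infinite, simple and finitely presented \cite{CFP}. We call the others \emph{charts}, and denote the set of charts by $\mathcal Y$.

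The group $V$ acts on $\mathcal Y$ by $y\mapsto vy$. Any nonempty clopen set can be cut into exactly $n$ cylinders for all large $n$. It follows that $V$ is transitive on $\mathcal Y$. It also follows that $V$ has two orbits on ordered pairs of charts with disjoint images, according to whether the images cover $\CC$ or not. The stabilizer $V_0$ of $\iota_0$ consists of the elements supported in $1\CC$, and is isomorphic to $V$.

For disjoint cylinders $u\CC$ and $u'\CC$, the \emph{swap} $(u\ u')\in V$ exchanges $u\xi$ with $u'\xi$ for all $\xi$ and fixes the other points. The identity $(u\ u')=(u0\ u'0)(u1\ u'1)$ shows that any conjugate of a swap is a product of swaps. As $V$ is simple, the swaps generate $V$.

Let $W$ be the right-angled Coxeter group generated by involutions $z_{y,i}$, where $y\in\mathcal Y$ and $i\in\Z$, with the relations
\[
[z_{y,i},z_{y',j}]=1\qquad\text{if } y=y' \text{ or } y(\CC)\cap y'(\CC)=\emptyset .
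\]
For $k\geq1$ let $W_k$ be the Coxeter subgroup generated by the $z_{y,i}$ with $1\leq i\leq k$. We let $V$ act on the first index and an infinite cyclic group $\langle\sigma\rangle$ shift the second one, and we set
\[
Q_\infty=W\rtimes(V\times\langle\sigma\rangle),\qquad Q_k=W_k\rtimes V\leq Q_\infty .
\]
The groups $Q_k$ are graph-wreath products in the sense of \cite{KM}. The group $Q_\infty$ is generated by $V$, $\sigma$ and one $z_{y,i}$. It has a homomorphism $\chi$ onto the lamplighter group $\mathcal L_2$ which kills $V$, sends $z_{y,i}$ to the $i$-th lamp and sends $\sigma$ to the shift. Thus $\chi(Q_k)\cong(\Z/2\Z)^k$. Put $K_0=Q_1\cap\ker\chi$. This subgroup contains $V$ and has index two in $Q_1$, so it is finitely generated.

\begin{lem}\label{lem:fp}
Each $Q_k$ is finitely presented and is generated by finitely many involutions.
\end{lem}

\begin{proof}
We argue as for wreath products in \cite{Cornulier}. Choose $v_1,v_2\in V$ such that the pairs $(\iota_0,v_l\iota_0)$ represent the two orbits of pairs with disjoint images. Add to $V$ generators $z_1,\dots,z_k$ and the relations
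\[
z_i^2=1,\qquad [z_i,z_j]=1,\qquad [z_i,V_0]=1,\qquad [z_i,v_lz_jv_l^{-1}]=1 .
\]
The first three families define the semidirect product of $V$ with a free product of copies of $(\Z/2\Z)^k$ indexed by $V/V_0=\mathcal Y$. The $V$-conjugates of the last family are the remaining relations of $W_k$. So we obtain $Q_k$, and finitely many relations suffice because $V_0$ is finitely generated. Finitely many swaps together with $z_1,\dots,z_k$ generate $Q_k$.
\end{proof}

\begin{lem}\label{lem:suitable}
There is a generating set $\mathcal A$ of $Q_\infty$ such that $\mathrm{Cay}(Q_\infty,\mathcal A)$ is hyperbolic, the action of $Q_\infty$ on it is acylindrical, and $K_0$ is suitable.
\end{lem}

\begin{proof}
Choose charts $y,y'$ whose images intersect and cover $\CC$. Put $z=z_{y,1}$, $z'=z_{y',1}$ and $\gamma=zz'\in K_0$. No Coxeter generator commutes with both $z$ and $z'$. The group $Q_\infty$ acts on the Cayley graph of $W$, with $V\times\langle\sigma\rangle$ fixing the vertex $1$.

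We use Tits' solution of the word problem \cite[Section 3.4]{Davis}. A word is geodesic unless it contains two occurrences of a generator which commutes with all the letters between them. Two geodesic words for the same element differ by interchanges of adjacent commuting letters. In particular $\Lambda=\langle z,z'\rangle$ spans a geodesic line on which $\gamma$ translates by $2$, and each segment of $\Lambda$ is the only geodesic between its endpoints.

For $x\in W$ write $x=\pi(x)x^*$, where $\pi(x)$ is a vertex of $\Lambda$ nearest to $x$. No geodesic word for $x^*$ begins with $z$ or $z'$. Suppose that $u=\pi(x_1)^{-1}\pi(x_2)$ has length at least $2$. Then the concatenation of geodesic words for $(x_1^*)^{-1}$, $u$ and $x_2^*$ is geodesic. Indeed, a cancelling pair with one letter on each side of $u$ would commute with both $z$ and $z'$. A cancelling pair with exactly one letter in $u$ would give a geodesic word for $x_1^*$ or $x_2^*$ beginning with $z$ or $z'$. Hence
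\begin{equation}\label{eq:gate}
d(x_1,x_2)=d(x_1,\Lambda)+d(\pi(x_1),\pi(x_2))+d(x_2,\Lambda)
\quad\text{if } d(\pi(x_1),\pi(x_2))\geq2 .
\end{equation}
It follows that balls disjoint from $\Lambda$ have uniformly bounded projections to $\Lambda$, that is, $\Lambda$ is strongly contracting.

Next we check that $\gamma$ is a WPD element: for every $r$ there is an $n$ such that only finitely many $g\in Q_\infty$ move both $1$ and $\gamma^n$ by at most $r$. Take $n\geq 2r+1$. For such a $g$, the projections of $g\cdot1$ and $g\cdot\gamma^n$ are within $2r$ of $1$ and $\gamma^n$. By \eqref{eq:gate} and uniqueness of the geodesic $g[1,\gamma^n]$, this geodesic contains a segment of $\Lambda$ of length $2$ lying within $2r$ of $[1,\gamma^n]$. So $g$ maps one of finitely many segments of $\Lambda$ of length $2$ to one of finitely many others.

It remains to see that such a segment has trivial pointwise stabilizer. After a translation its vertices are $z,1,z'$. An element fixing them has the form $v\sigma^j$ with $j=0$, $vy=y$ and $vy'=y'$. Then $v=1$, because the images of $y$ and $y'$ cover $\CC$.

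By \cite[Theorem H]{BBF}, a WPD element with a strongly contracting axis is a loxodromic WPD element for some action on a quasi-tree. By \cite[Theorem 1.4]{Osin}, it is then loxodromic for an acylindrical action on a hyperbolic Cayley graph. This gives $\mathcal A$.

The group $K_0$ contains $\gamma$ and $V$, so it acts non-elementarily. A finite subgroup normalized by $K_0$ is centralized by the infinite simple group $V$. Suppose that $wv\sigma^j$ centralizes $V$, where $w\in W$. Then $v=1$, and the finite set of generators occurring in the geodesic words for $w$ is $V$-invariant, hence empty. So the centralizer of $V$ is $\langle\sigma\rangle$, which is torsion-free.
\end{proof}

\section{Free subgroups and cone-off spaces for a free product}\label{sec:cone}

In this section $Q$, $\mathcal A$ and $K$ are as in Theorem \ref{thm:rips}. We write
\[
X_Q=\mathrm{Cay}(Q,\mathcal A),\qquad \Gamma=Q*\langle t\rangle,\qquad X=\mathrm{Cay}(\Gamma,\mathcal A\cup\{t\}).
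\]
We call the $t$-edges of $X$ \emph{bridges}. Each bridge separates $X$. After removing all bridges we are left with copies of $X_Q$, one for each coset $gQ$, which we call \emph{pieces}. The nearest point projection to a piece is $1$-Lipschitz.

Every $g\in\Gamma$ has a unique normal form $x_0t^{\varepsilon_1}x_1\cdots t^{\varepsilon_n}x_n$, with $\varepsilon_i=\pm1$, $x_i\in Q$, and $x_i\neq1$ whenever $\varepsilon_{i+1}=-\varepsilon_i$. The $x_i$ are the \emph{syllables} of $g$. A geodesic from $h$ to $hg$ crosses $n$ bridges and visits $n+1$ distinct pieces. In the piece corresponding to $x_i$ it enters at a vertex $p$ and exits at $px_i$, and these two vertices are the projections of $h$ and $hg$ to that piece.

\begin{lem}\label{lem:X}
The graph $X$ is hyperbolic, and $\Gamma$ acts on it acylindrically.
\end{lem}

\begin{proof}
Hyperbolicity holds because $X$ is a tree of copies of $X_Q$. Let $g$ move two vertices $x,y$ by at most $r$. Then $g$ moves every point of a geodesic $[x,y]$ by at most some $r'$ which depends only on $r$ and $X$.

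Suppose that $[x,y]$ contains a bridge $e$ at distance more than $r$ from $x$ and $y$. Then $e$ separates $g^{-1}x$ from $g^{-1}y$, so $ge$ lies on $[x,y]$. Since $\Gamma$ acts freely on vertices, there are at most $2r'+1$ possibilities for $g$.

Otherwise $[x,y]$ has a subsegment $[x',y']$ of length at least $d(x,y)-2r-2$ in one piece. If this length exceeds $2r'$, then $g$ preserves the piece: if not, the bridge leading from the piece towards its image would be within $r'$ of both $x'$ and $y'$. Now the acylindricity of the action on $X_Q$ applies.
\end{proof}

We write $Y^{+r}$ for the $r$-neighbourhood of a set $Y$. A subgroup $P$ is \emph{geometrically separated} in a Cayley graph if, for every $r$, the diameters of the sets $P\cap(gP)^{+r}$ with $g\notin P$ are uniformly bounded. We will use the following fact.
\begin{quote}
For every $n$, the suitable subgroup $K$ contains a free subgroup of rank $n$ which is quasi-isometrically embedded and geometrically separated in $X_Q$.
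\end{quote}
Indeed, a subgroup generated by $n$ long independent simple random walks on $K$ has these properties with high probability. See \cite{TT,MS}, and \cite[Theorems 1.1 and 1.9]{AH} applied to the trivial subgroup.

\begin{lem}\label{lem:P}
Let $e_1,\dots,e_m\in\Gamma$ have normal forms which begin and end with $t^{\pm1}$. Then there are $b_1,b_2,c_{\pm1},\dots,c_{\pm m}\in K$ such that the elements
\[
b_1,\quad b_2,\quad u_j=c_je_jc_{-j}^{-1}\quad(1\leq j\leq m)
\]
freely generate a subgroup $P$ which is quasi-isometrically embedded and geometrically separated in $X$.
\end{lem}

\begin{proof}
Let $E\leq K$ be as in the fact above, with basis $b_1,b_2,c_{\pm1},\dots,c_{\pm m}$, and put $E_0=\langle b_1,b_2\rangle$. Then $E_0$ is also geometrically separated in $X_Q$. For cosets not contained in $E$ this follows from the separation of $E$. Cosets contained in $E$ span disjoint subtrees of the Cayley tree of $E$, and this tree is quasi-isometrically embedded in $X_Q$.

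Replace each $c_j$ by a high power, so that no nontrivial element $c_i^{-1}\beta c_j$ with $\beta\in E_0$ is a syllable of any $e_l^{\pm1}$. Note that a nontrivial element $c_i^{-1}\beta c_j$ determines $i$. Let $C_0$ be the largest length of a $c_j$ in $X_Q$.

Put $e_{-j}=e_j^{-1}$ and $u_{-j}=u_j^{-1}$. A reduced word in the proposed basis has the form $\beta_0u_{j_1}\beta_1\cdots u_{j_l}\beta_l$, where $\beta_i\in E_0$, and $\beta_i\neq1$ if $j_{i+1}=-j_i$. For $l\geq1$ it equals
\begin{equation}\label{eq:nf}
(\beta_0c_{j_1})\,e_{j_1}\,(c_{-j_1}^{-1}\beta_1c_{j_2})\,e_{j_2}\cdots e_{j_l}\,(c_{-j_l}^{-1}\beta_l).
\end{equation}
The bracketed elements are nontrivial, so this is a normal form. We call these syllables, or $\beta_0$ if $l=0$, \emph{principal}. As $E$ is quasi-isometrically embedded, the length of \eqref{eq:nf} in $X$ is at least a fixed positive multiple of the length of the reduced word. So $P$ is free on the given basis and is quasi-isometrically embedded.

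Consider a geodesic between two points of a coset $gP$. It traverses each principal syllable in a piece $hQ$ with $h\in gP$, entering and exiting within $C_0$ of $hE_0$. For a syllable $c_i^{-1}\beta c_j$ lying between two bridges, we can take $h$ such that the entry point is $hc_i$.

Now fix $r$, and let $h_1,h_2\in P$ and $h_1',h_2'\in gP$ satisfy $d(h_i,h_i')\leq r$. We must show that $g\in P$ once $d(h_1,h_2)$ is large in terms of $r$.

\smallskip
\noindent\textsc{Case 1.} The element $h_1^{-1}h_2$ has a syllable of length more than $D$, where $D=D(r)$ is large.

Since projections are $1$-Lipschitz, $[h_1',h_2']$ visits the corresponding piece, and its entry and exit points are within $r$ of those of $[h_1,h_2]$. Non-principal syllables have bounded length, so for large $D$ both syllables are principal. The piece is therefore $hQ=h'Q$ with $h\in P$ and $h'\in gP$. Moreover $hE_0$ contains two points, at distance at least $D-2C_0$ from each other, which are within $r+2C_0$ of $h'E_0$. For large $D$ the separation of $E_0$ gives $h^{-1}h'\in E_0$. Hence $g\in P$.

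\smallskip
\noindent\textsc{Case 2.} All syllables of $h_1^{-1}h_2$ have length at most $D$.

If $d(h_1,h_2)$ is large, there is a principal syllable $c_i^{-1}\beta c_j$ lying between two bridges which are at distance more than $r$ from $h_1$ and $h_2$. Its entry point is $hc_i$ with $h\in P$. The geodesic $[h_1',h_2']$ crosses the same two bridges in the same order, so it has the same syllable with the same entry point. By the choice of the $c_j$, this syllable is principal for $[h_1',h_2']$ as well. Since it determines $i$, the entry point is $h'c_i$ with $h'\in gP$. Thus $h=h'$ and $g\in P$.
\end{proof}

\begin{lem}\label{lem:N}
Let $P$ be the free group with basis $b_1,b_2,u_1,\dots,u_m$, and let $L\geq1$. There is a normal subgroup $N$ of finite index in $P$ such that $P=\langle b_1,b_2\rangle N$ and $N$ contains no nontrivial word of length at most $L$.
\end{lem}

\begin{proof}
The ball $\mathcal B$ of radius $L$ in $P$ has odd cardinality. Left multiplication by a basis element is a partial permutation of $\mathcal B$ without cycles. Add two new points $p,p'$ to $\mathcal B$ and extend these partial permutations as follows. Extend $b_1$ to a single cycle on $\mathcal B\cup\{p,p'\}$ which sends $p$ to $p'$. Extend $b_2$ to the product of a $|\mathcal B|$-cycle on $\mathcal B$ and the transposition of $p$ and $p'$. Extend the $u_j$ arbitrarily.

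Then $b_1$ and $b_2^{|\mathcal B|}$ generate the full symmetric group, and every $f\in\mathcal B$ sends the point $1$ to $f$. Take for $N$ the kernel of this action.
\end{proof}

We now recall the cone-off construction from \cite[Sections 4 and 5]{Cou16}. A subset $Y$ of a $\delta$-hyperbolic geodesic space $(X,d)$ is \emph{strongly quasi-convex} if it is $2\delta$-quasi-convex and its induced length metric is at most $d+8\delta$. Suppose that $\Gamma$ acts on $X$ by isometries. The \emph{cone-off} $(\dot X,\dot d)$ of radius $\rho$ is obtained by attaching to each translate of $Y$ the hyperbolic cone $Y\times[0,\rho]/Y\times\{0\}$ along its base. It is a length space on which $\Gamma$ acts by isometries. A path can leave a cone only through $X$, and the distance from a point of a cone to $X$ is realized radially. For $x,x'\in X$ we have $\dot d(x,x')\leq d(x,x')$, and
\begin{equation}\label{eq:cone}
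d(x,x')\leq\pi\sinh\bigl(\dot d(x,x')/2\bigr)\qquad\text{if }\dot d(x,x')<2\rho .
\end{equation}

We need the following part of the small cancellation theorem of Delzant--Gromov and Coulon; see \cite[Propositions 3.15 and 6.7]{Cou14}, \cite[Section 5]{Cou16} and \cite[Lemma 6.3]{LS}.

\begin{prop}\label{prop:sc}
There are positive constants $\delta_0,\delta_1,\Delta_0,\rho_0$ with the following property. Let $\Gamma$ act by isometries on a $\delta$-hyperbolic geodesic space $X$, where $\delta\leq\delta_0$. Let $Y$ be a strongly quasi-convex subset with stabilizer $P$, let $N$ be a normal subgroup of $P$, and let $\rho\geq\rho_0$. Assume that
\begin{enumerate}
\item[(i)] $Y^{+20\delta}\cap(gY)^{+20\delta}$ has diameter at most $\Delta_0$ for all $g\notin P$;
\item[(ii)] every nontrivial element of $N$ moves every point of $X$ by at least $200\pi\sinh\rho$.
\end{enumerate}
Then $\bar X=\dot X/\ncl{N}$ is a $\delta_1$-hyperbolic length space on which $\Gamma/\ncl{N}$ acts by isometries. For every $x\in X$, the projection $\zeta\colon\dot X\to\bar X$ maps the ball $B(x,\rho/20)$ isometrically onto $B(\zeta(x),\rho/20)$.
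\end{prop}

\section{Growth rate estimates}

Our lower bounds come from the following result of Fujiwara \cite[Lemma 2.8, Remark 2.9 and Proposition 2.10]{Fuj}. It extends work of Arzhantseva and Lysenok on hyperbolic groups.

\begin{lem}\label{lem:lower}
Let a group act acylindrically on a hyperbolic graph. There are constants $\alpha>0$ and $M$, depending only on the hyperbolicity and acylindricity constants, with the following property. If a finite subset $S$ contains a loxodromic element and $\langle S\rangle$ is not virtually cyclic, then
\[
\omega(\langle S\rangle,S)\geq\alpha|S|^\alpha ,
\]
and some two elements of $S$-length at most $M$ freely generate a free group.
\end{lem}

For the upper bounds we use Grigorchuk's group $\GG$. It is generated by four involutions $a,b,c,d$ acting on $\CC$ and on finite words. The element $a$ changes the first letter, and
\[
b=(a,c),\qquad c=(a,d),\qquad d=(1,b),
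\]
where $g=(g_0,g_1)$ means $g(x\xi)=x\,g_x(\xi)$ for $x\in\{0,1\}$. The group $\GG$ is transitive on $\{0,1\}^n$ for every $n$, and it has subexponential growth \cite{Grigorchuk}.

The set $B=\{1,b,c,d\}$ is a Klein four-group. It fixes $1^\infty$ and maps $1^n0\eta$ into $\{1^n0\eta,\,1^n0\,a(\eta)\}$, so its orbits have at most two points. Consequently a ball of radius $r$ in the Schreier graph of $\GG$ on $\CC$ has at most $2r+1$ points.

For $\xi\in\CC$ and a word $w=s_1\cdots s_l$ in $a,b,c,d$ put
\[
U(\xi)=B\xi\cup Ba\xi,\qquad O(w,\xi)=\bigcup_{i=0}^{l}s_1\cdots s_i\,U(\xi).
\]
The next lemma is a version of the bound on inverted orbits in \cite{BE12}, with a cruder exponent but valid uniformly at all points. The use of weights goes back to Bartholdi \cite{Bartholdi}.

\begin{lem}\label{lem:orbit}
If $w$ has length at most $r$, where $r\geq1$, then $|O(w,\xi)|\leq52\,r^{0.91}$ for every $\xi\in\CC$.
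\end{lem}

\begin{proof}
Give $a,b,c,d$ the weights $3,5,4,3$, and let $\|w\|$ be the total weight of $w$. Replacing two adjacent letters from $\{b,c,d\}$ by their product in $B$ does not increase the weight. It does not change $O(w,\xi)$ either, since $U(\xi)$ is $B$-invariant. So we may assume that no two such letters are adjacent.

For $x\in\{0,1\}$ define letters $x_i$ by $s_1\cdots s_i(x_i\CC)=x\CC$. Let $w_x$ be the word obtained from $w$ by deleting the letters $a$ and replacing every other $s_i$ by its component $(s_i)_{x_i}$. Then for each $i$ there is a prefix $g$ of $w_x$ such that $s_1\cdots s_i(x_i\eta)=x\,g(\eta)$ for all $\eta$. Let $\xi'$ be $\xi$ without its first letter. Since $U(\xi')$ contains $\xi',a\xi',b\xi',c\xi',d\xi'$, we have $U(\xi)\subset0\,U(\xi')\cup1\,U(\xi')$. Hence
\[
O(w,\xi)\subset 0\,O(w_0,\xi')\ \cup\ 1\,O(w_1,\xi').
\]

The letters $b,c,d$ contribute $7,6,5$ to $\|w_0\|+\|w_1\|$, and their weights increased by $\|a\|$ are $8,7,6$. The number of letters $a$ in $w$ is at least the number of other letters minus one. Therefore
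\[
\|w_0\|+\|w_1\|\leq\tfrac78\bigl(\|w\|+3\bigr)\leq\tfrac78\|w\|+3 .
\]
After $j$ such steps we have $2^j$ words of total weight at most $5r(7/8)^j+3\cdot2^j$. The trivial bound $|O(w',\eta)|\leq4(\|w'\|+1)$ now gives
\[
|O(w,\xi)|\leq20\,r\,(7/8)^j+16\cdot2^j .
\]
Choose $j$ with $\sqrt r\leq2^j<2\sqrt r$, and note that $\frac12\log_2(8/7)>0.09$.
\end{proof}

\begin{prop}\label{prop:small}
For every $k\geq1$ we have $\Omega(Q_k)=1$.
\end{prop}

\begin{proof}
For a nonempty word $u$ define an endomorphism $\phi_u$ of $Q_k$ as follows. It sends $z_{y,i}$ to $z_{\iota_uy,i}$. It sends $v\in V$ to the element which acts as $\iota_uv\iota_u^{-1}$ on $u\CC$ and trivially elsewhere. If $u\CC$ and $u'\CC$ are disjoint, then $\phi_u(Q_k)$ and $\phi_{u'}(Q_k)$ commute. If $v\in V$ and $v\iota_u=\iota_{u'}$, then $v\phi_u(q)v^{-1}=\phi_{u'}(q)$ for all $q\in Q_k$.

Let $\pi_n\colon\GG\to V$ be the homomorphism given by $\pi_n(g)(u\xi)=g(u)\xi$ for $u\in\{0,1\}^n$. Fix involutions $q_1,\dots,q_m$ generating $Q_k$, and points $\xi_0,\dots,\xi_m\in\CC$ in distinct $\GG$-orbits. Let $x_i$ be the prefix of $\xi_i$ of length $n$. We define $S_n$ to consist of the following elements:
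\begin{enumerate}
\item $\pi_n(a),\pi_n(b),\pi_n(c),\pi_n(d)$;
\item $\phi_{x_i}(q_i)$ for $1\leq i\leq m$;
\item the swaps $(x_00\ \ s(x_0)0)$, for those $s\in\{a,b,c,d\}$ with $s(x_0)\neq x_0$.
\end{enumerate}
All of them are their own inverses.

We first show that $S_n$ generates $Q_k$. Since $\GG$ is transitive on $\{0,1\}^n$, the group $\langle S_n\rangle$ contains $\phi_u(Q_k)$ for all $u\in\{0,1\}^n$. The pairs $\{g(x_0),gs(x_0)\}$, with $g\in\GG$ and $s\in\{a,b,c,d\}$, form a connected graph on $\{0,1\}^n$. So the conjugates of the swaps of type (3) by $\pi_n(\GG)$ generate all swaps $(u0\ u'0)$ with $u,u'\in\{0,1\}^n$.

Take any swap of two words longer than $n$, and let $u,u'$ be their prefixes of length $n$. If $u=u'$, the swap lies in $\phi_u(V)$. Otherwise an element of $\phi_u(V)\phi_{u'}(V)$ conjugates it to $(u0\ u'0)$. Every swap is a product of swaps of this kind, so $V\leq\langle S_n\rangle$. As $V$ is transitive on $\mathcal Y$, all generators of $W_k$ lie in $\langle S_n\rangle$ too.

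Now fix $r\geq1$ and put $D=\lfloor52\,r^{0.91}\rfloor$. Let $Z_i$ be the set of prefixes of length $n$ of the points at distance at most $r+1$ from $\xi_i$ in the Schreier graph. Then $|Z_i|\leq2r+3$. Choose $n$ so large that $Z_0,\dots,Z_m$ are pairwise disjoint.

Consider a product of at most $r$ elements of $S_n$, and let $w$ be the word in $a,b,c,d$ formed by its factors of type (1). Moving these factors to the right, we write the product as $h\,\pi_n(w)$. Here $h$ is a product of elements
\[
\phi_{g(x_i)}(q_i)\quad(1\leq i\leq m)\qquad\text{and}\qquad(g(x_0)0\ \ gs(x_0)0),
\]
where $g$ runs over prefixes of $w$. The words $g(x_i)$ lie in $Z_i$, and the words $g(x_0),gs(x_0)$ lie in $Z_0$. By Lemma \ref{lem:orbit}, at most $D$ words from each $Z_i$ occur.

Since the $Z_i$ are disjoint, factors belonging to different indices $i$ commute. We can therefore write $h=h_0h_1\cdots h_m$, where $h_i$ collects the factors belonging to $Z_i$. For $i\geq1$, the element $h_i$ is a product of at most $D$ of the commuting involutions $\phi_u(q_i)$ with $u\in Z_i$. This leaves at most $(2r+4)^D$ possibilities. The element $h_0$ permutes the cylinders $u0\CC$ with $u\in Z_0$ by prefix replacement, and moves at most $D$ of them. It is thus a product of at most $D$ transpositions, which leaves at most $(2r+3)^{2D}$ possibilities. By \eqref{eq:omega},
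\[
\Omega(Q_k)\leq F_{Q_k,S_n}(r)^{1/r}\leq\Bigl(F_{\GG,\{a,b,c,d\}}(r)\,(2r+4)^{(m+2)D}\Bigr)^{1/r}.
\]
The right hand side tends to $1$ as $r\to\infty$.
\end{proof}

Together with Lemmas \ref{lem:fp} and \ref{lem:suitable}, this shows that each $Q_k$ is a finitely presented acylindrically hyperbolic group of non-uniform exponential growth.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:rips}}

\begin{proof}[Proof of Theorem \ref{thm:rips}]
Choose finite symmetric generating sets of $K$ and $Q$ which do not contain $1$. Let $e_1,\dots,e_m$ be the list of the elements
\begin{equation}\label{eq:list}
t^2,\qquad txt^{-1},\qquad t(qxq^{-1})t^{-1},\qquad t(tqt^{-1}q^{-1})t^{-1},
\end{equation}
where $x$ and $q$ run over the generators of $K$ and $Q$ respectively. Their normal forms begin and end with $t^{\pm1}$. Let $P$ be the subgroup given by Lemma \ref{lem:P}.

\smallskip
\noindent\textsc{Step 1.} The choice of the quotient.

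Choose $A$ such that $Y=P^{+A}$ contains all geodesics of $X$ between points of $P$. Then $Y$ is quasi-convex, and its length metric is at most $d+4A$. After increasing the hyperbolicity constant $\delta$ of $X$, we may assume that $Y$ is strongly quasi-convex. By geometric separation, the stabilizer of $Y$ is $P$, and the diameters in condition (i) of Proposition \ref{prop:sc} are bounded. We rescale $X$ once and for all, by a factor at most $1$, so that $\delta\leq\delta_0$ and (i) holds.

There are constants $\kappa\geq\kappa_0\geq1$, depending only on $\delta_1$, such that the following standard facts hold in every $\delta_1$-hyperbolic length space.
\begin{itemize}
\item An action is acylindrical as soon as the defining condition holds for $r=\kappa_0$ \cite[Proposition 5.31]{DGO}.
\item An isometry which moves two points $x,y$ by at most $\kappa_0$ moves every point of a path from $x$ to $y$ of length at most $d(x,y)+1$ by at most $\kappa$.
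\item An isometry with bounded orbits has an orbit of diameter at most $\kappa$.
\end{itemize}
Put $r_1=\pi\sinh(3\kappa/2)$. Let $R(r_1)$ and $\nu(r_1)$ be acylindricity constants for the rescaled space $X$, which exist by Lemma \ref{lem:X}. Choose $\rho$ such that
\[
\rho\geq\rho_0,\qquad\rho\geq1000\kappa,\qquad\rho/100-2\kappa\geq R(r_1).
\]

Finally let $N$ be given by Lemma \ref{lem:N} for a large $L$. Since $N$ is normal in $P$, each nontrivial $h\in N$ has cyclically reduced length more than $L$. Since $P$ is quasi-isometrically embedded, the quantity $\lim_n d(x,h^nx)/n$ is at least a fixed positive multiple of $L$. This quantity is a lower bound for $d(x,hx)$, so condition (ii) holds for large $L$.

We put $\bar\Gamma=\Gamma/\ncl{N}$, and take $\bar X$ and $\zeta$ from Proposition \ref{prop:sc}. The vertices in $\mathcal A\cup\{1\}$ lie in $B(1,\rho/20)$, where $\zeta$ is injective. This proves (c).

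\smallskip
\noindent\textsc{Step 2.} Proof of (a).

As $P=\langle b_1,b_2\rangle N$, the group $\bar P$ is finite and contained in $\bar K$. Hence $\bar e_j=\bar c_j^{-1}\bar u_j\bar c_{-j}\in\bar K$ for all $j$. The first two families in \eqref{eq:list} give $\bar t^{\,2}\in\bar K$ and $\bar t\bar K\bar t^{-1}\leq\bar K$, so $\bar t$ normalizes $\bar K$. The third family then shows that $\bar Q$ normalizes $\bar K$, and the fourth shows that $\bar t$ is central modulo $\bar K$.

Thus $\bar\Gamma/\bar K$ is naturally a quotient of $(Q/\ncl{K})\times\langle t\mid t^2\rangle$. Conversely, the natural map from $\Gamma$ to this product kills $K$ and all the $e_j$. It therefore kills $P$ and factors through $\bar\Gamma/\bar K$. This proves (a). In particular, an element of $\Gamma$ maps into $\bar Q$ exactly when its exponent sum in $t$ is even.

\smallskip
\noindent\textsc{Step 3.} The action on $\bar X$ is acylindrical.

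Here and in Step 4 we use lifting arguments of the kind found in \cite[Section 5.2]{DGO} and \cite{Cou16}. We start with an alternative.
\begin{quote}
$(*)$ Suppose that all elements of a set $\Phi\subset\bar\Gamma$ move a point of $\bar X$ by at most $\kappa$. Then either $\Phi$ lies in a conjugate of $\bar P$, or this point is within $\kappa$ of a point of $\zeta(X)$, which the elements of $\Phi$ then move by at most $3\kappa$.
\end{quote}
To see this, let $p\in\dot X$ be a preimage of the point. If $\dot d(p,X)\leq\kappa$, we are in the second case. Otherwise every element of $\Phi$ has a lift $g\in\Gamma$ with $\dot d(p,gp)<\dot d(p,X)$. Such a lift preserves the cone containing $p$, and the stabilizer of this cone is a conjugate of $P$.

Let two points of $\bar X$ be at distance at least $\rho$, and let $\Phi$ be the set of elements moving both by at most $\kappa_0$. On an almost shortest path between them we find two points at distance $\rho/100$ which $\Phi$ moves by at most $\kappa$. Apply $(*)$ to both. If the first case occurs for either of them, then $|\Phi|\leq[P:N]$.

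Otherwise we obtain points $\bar p,\bar q\in\zeta(X)$ which $\Phi$ moves by at most $3\kappa$, and whose distance differs from $\rho/100$ by at most $2\kappa$. Lift $\bar p$ to $p\in X$, and lift $\bar q$ to a point $q\in X$ in the ball $B(p,\rho/20)$ of $\dot X$. Since $\zeta$ is an isometry on this ball, each $\bar g\in\Phi$ has a lift $g$ with $\dot d(p,gp)\leq3\kappa$. Moreover
\[
\dot d(p,gq)\leq3\kappa+\rho/100+2\kappa<\rho/20 .
\]
So $gq$ lies in the same ball, and $\dot d(q,gq)=d(\bar q,\bar g\bar q)\leq3\kappa$. By \eqref{eq:cone}, the element $g$ moves both $p$ and $q$ by at most $r_1$ in $X$. Since $d(p,q)\geq\dot d(p,q)\geq R(r_1)$, we get $|\Phi|\leq\nu(r_1)$. Hence the action is acylindrical.

\smallskip
\noindent\textsc{Step 4.} Elements with bounded orbits in $\bar X$ lie in $\bar Q$.

Let $\bar g$ be such an element. Apply $(*)$ to $\Phi=\langle\bar g\rangle$ and a point whose orbit has diameter at most $\kappa$. In the first case $\bar g\in\bar K\leq\bar Q$.

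In the second case there is $p\in X$ such that all powers of $\bar g$ move $\zeta(p)$ by at most $3\kappa$. Choose a lift $g$ with $\dot d(p,gp)\leq3\kappa$. If $\dot d(p,g^jp)\leq3\kappa$, then $\dot d(p,g^{j+1}p)\leq6\kappa<\rho/20$. This last distance is therefore equal to the corresponding distance in $\bar X$, which is at most $3\kappa$. By induction and \eqref{eq:cone}, the element $g$ has a bounded orbit in $X$. The exponent sum in $t$ is a Lipschitz function on the vertices of $X$, so it vanishes on $g$. Hence $\bar g\in\bar Q$.

\smallskip
To finish, replace $\bar X$ by the graph with vertex set $\bar X$ in which points at distance at most $1$ are adjacent. This graph is equivariantly quasi-isometric to $\bar X$, so it is hyperbolic and the action on it is acylindrical. By Step 4 every element outside $\bar Q$ has unbounded orbits, and is therefore loxodromic. This proves (b).
\end{proof}

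\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:rips} to $Q=Q_\infty$, $K=K_0$ and the set $\mathcal A$ from Lemma \ref{lem:suitable}. We may first add a nontrivial element of $V$ to $\mathcal A$, since this changes the Cayley graph by an equivariant quasi-isometry. By (c) and simplicity, $V$ embeds in $\bar\Gamma$. For $k\geq1$ put
\[
H_k=\bar Q_k,\qquad G_k=\langle H_k,\bar t\,\rangle .
\]
Both groups contain $\bar K_0$, and so they contain $V$.

Since $V\leq K_0$, the image of $Q_k$ in $Q_\infty/\ncl{K_0}$ is generated by $k$ commuting involutions. This image maps onto $\chi(Q_k)\cong(\Z/2\Z)^k$, because $\chi$ kills $K_0$. Part (a) of Theorem \ref{thm:rips} now gives
\begin{equation}\label{eq:quot}
H_k/\bar K_0\cong(\Z/2\Z)^k,\qquad G_k/\bar K_0\cong(\Z/2\Z)^{k+1},\qquad H_k=G_k\cap\bar Q_\infty .
\end{equation}

Let $S$ be a finite generating set of $G_k$. By \eqref{eq:quot} it has at least $k+1$ elements, and one of them lies outside $\bar Q_\infty$. This element is loxodromic by part (b). The group $G_k$ is not virtually cyclic, so Lemma \ref{lem:lower} applies. All the $G_k$ lie in the single group $\bar\Gamma$, so the constants $\alpha$ and $M$ do not depend on $k$. We obtain
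\begin{equation}\label{eq:large}
\Omega(G_k)\geq\alpha(k+1)^\alpha ,
\end{equation}
together with a free pair of $S$-length at most $M$ for every $S$. On the other hand $\Omega(H_k)=1$ by Proposition \ref{prop:small}.

It remains to achieve finite presentability. Fix $k$ with $\alpha(k+1)^\alpha\geq C$, and let $q_1,\dots,q_m$ generate $Q_k$. As $H_k$ has index two in $G_k$, there are $w_0,\dots,w_m\in Q_k$ with $\bar t^{\,2}=\bar w_0$ and $\bar t\bar q_i\bar t^{-1}=\bar w_i$. Define
\[
G=\bigl\langle Q_k,t\ \big|\ t^2=w_0,\ \ tq_it^{-1}=w_i\ \ (1\leq i\leq m)\bigr\rangle ,
\]
and let $H$ be the image of $Q_k$ in $G$. The group $G$ is finitely presented by Lemma \ref{lem:fp}. The relations show that $t$ normalizes $H$ and that $[G:H]\leq2$. The index is exactly $2$, because every relation has even exponent sum in $t$.

Since $H$ is a quotient of $Q_k$, we have $\Omega(H)=1$. Since $G$ maps onto $G_k$, we have $\Omega(G)\geq\Omega(G_k)\geq C$. Finally, any generating set of $G$ maps to a generating set of $G_k$, and two words which freely generate a free group in $G_k$ also do so in $G$.
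\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) By \eqref{eq:quot}, the group $H_1$ is normal of index $2^k$ in $G_k$. It therefore has exponential growth. We have $\Omega(H_1)=1$, while $\Omega(G_k)\to\infty$ by \eqref{eq:large}.

(b) Let $G$ and $H$ be as in Theorem \ref{thm:main}. Given a finite generating set $S$ of $G$, take a free pair $x,y$ of length at most $M$. Let $A\subset G$ be finite and nonempty. Right multiplication by $x$ and $y$ defines a forest on $A$, in which fewer than half of the vertices have degree $4$. Each of the four elements $x^{\pm1},y^{\pm1}$ moves at most $M|\partial_SA|$ points of $A$ out of $A$. Hence $|\partial_SA|/|A|\geq1/(8M)$.

For a finite generating set $S$ of $H$ and the ball $A$ of radius $n$, we have
\[
|\partial_SA|/|A|\leq1-F_{H,S}(n-1)/F_{H,S}(n).
\]
The infimum of the right hand side over $n$ is at most $1-1/\omega(H,S)$. This is arbitrarily small because $\Omega(H)=1$.
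\end{proof}

\begin{rem}
Our groups contain both free subgroups and Thompson's group $V$. We do not know whether uniform exponential growth passes to subgroups of finite index for amenable groups, or for residually finite groups.
\end{rem}

\end{document}
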